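\documentclass[11pt,fleqn,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\result}{\bullet\quad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}}

\begin{document}

\par\noindent{\LARGE\bf
Symmetries of Kolmogorov equations\\ and higher-spin Schwarzian measures\par}

\vspace{8mm}\par\noindent\hspace*{10mm}\parbox{140mm}{\small
The higher-spin Schwarzian theory is a formal integral over closed convex curves
in a real projective space modulo projective transformations.
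Its known rigorous treatment covers the projective line.
We construct the theory as a finite measure for every split real simple Lie group~$G$.
The starting point is a Kolmogorov backward equation whose operator is the Casimir operator of~$G$,
so that $G$ acts on it by point symmetries.
A Lie reduction of the associated path measure shows that the total mass is an explicit multiple of
$\beta^{-\dim G/2}\exp(2\pi^2|\rho^\vee|^2/\beta)$, where $\beta$ is the period.
This proves the formula predicted in the physics literature.
We express the mean of any observable supported on an arc as a Wiener integral
and compute the noncrossing correlation functions.
We also prove the sharp lower bound for the action.
}\par\vspace{4mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}\label{sec:Intro}

Ultraparabolic Kolmogorov equations describe a Brownian motion jointly with time integrals of functions of it.
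Integrals of exponential functions arise in option pricing, in models of directed polymers
and in two-dimensional gravity~\cite{BAK,OC,Yor}.
The simplest equation of this kind is
\begin{gather}\label{eq:Fine}
u_t+xu_y=x^2u_{xx}.
\end{gather}
Koval and Popovych~\cite{KP}, who named it the fine Kolmogorov backward equation,
showed that M\"obius transformations of~$y$, supplemented with an exponential multiplier, are its point symmetries.
They observed that $x^2\p_x^2-x\p_y$ is the Casimir operator of the corresponding algebra ${\rm sl}(2,\mathbb R)$
and used this fact to analyze invariant solutions.
We apply their idea to a problem of constructive field theory, which is not considered in~\cite{KP}.

Consider the operators with real $\beta$-periodic coefficients
\begin{gather}\label{eq:L}
L=\p_t^n+q_2(t)\p_t^{n-2}+\dots+q_n(t).
\end{gather}
Call $L$ \emph{convex} if its monodromy is $\pm1$ and each nonzero solution of $Ly=0$
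has fewer than $n$ zeros on $[0,\beta)$, counted with multiplicities.
Such operators describe parameterized closed convex curves in~$\mathbb{RP}^{n-1}$ modulo projective transformations.
They form the vacuum symplectic leaf of the Gelfand--Dickey bracket, that is, of the classical $W_n$-algebra, cf.~\cite{DS,OK}.
The \emph{higher-spin Schwarzian theory} is the formal measure
\begin{gather}\label{eq:Formal}
\exp\bigg(\int_0^\beta q_2\,dt\bigg)\mathcal DL
\end{gather}
on this leaf, where $\mathcal DL$ stands for the symplectic volume.

For $n=2$, the function $2q_2$ is a Schwarzian derivative,
and \eqref{eq:Formal} governs Jackiw--Teitelboim gravity and the low-energy regime of the Sachdev--Ye--Kitaev model.
Its total mass, called the partition function, was computed by Stanford and Witten~\cite{SW};
see~\cite{BAK,BS,KS,MTV,Yang} for other approaches and for correlation functions.
Bauerschmidt, Losev and Wildemann~\cite{BLW} constructed the measure and proved the formula for its mass.
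Losev~\cite{Losev} proved the formulas of~\cite{MTV} for noncrossing correlation functions.

For $n\geqslant3$, the theory arises as the boundary description of higher-spin gravity~\cite{GGS}.
One-loop computations, limits of $W_n$-characters and formal localization~\cite{Datta,GGS,GGPPS,Kruthoff}
lead to the prediction that, in our normalization,
\begin{gather}\label{eq:Prediction}
Z(\beta)={\rm const}\cdot\beta^{-(n^2-1)/2}\exp\frac{\pi^2n(n^2-1)}{6\beta}.
\end{gather}
The problem is to define \eqref{eq:Formal} as a measure, to show that it is finite and to prove~\eqref{eq:Prediction}.
As far as we know, this has not been done for any $n\geqslant3$.
The method of~\cite{BLW} rests on quasi-invariance under diffeomorphisms of~$\mathbb{RP}^1$,
whereas diffeomorphisms of~$\mathbb{RP}^{n-1}$ do not preserve convexity.
We solve the problem for all~$n$ and, more generally, for all split real simple groups.
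As in~\cite{BLW}, the formal expression is interpreted as a weighted Wiener measure.

Several ingredients are known.
The reduction of the Casimir operator to the quantum Toda lattice is due to Kostant~\cite{Kostant}.
The diffusion that we use in a single chart was studied by Yor and Matsumoto in rank one~\cite{MY,Yor},
by O'Connell for ${\rm sl}(n,\mathbb R)$~\cite{OC} and by Chhaibi in general~\cite{Chhaibi}, building on~\cite{BBO}.
These works contain its total positivity, its relation to the Toda lattice and, in essence,
formulas~\eqref{eq:Transform} and~\eqref{eq:Theta} below.
In rank one, invariant propagators were glued into loops at the physical level of rigor in~\cite{KS,Yang}.
A closed convex curve never stays in one chart.
Our contribution is to use the entire point symmetry group to pass between charts,
which makes it possible to close up the paths and to factor out~$G$.

The plan is the following.
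Section~\ref{sec:Casimir} introduces the analog of~\eqref{eq:Fine} for~$G$ and lifts its symmetries to path measures.
Section~\ref{sec:Convex} treats the geometry of convex paths,
and Section~\ref{sec:Reduction} carries out the Lie reduction.
In Section~\ref{sec:Loops} we construct the measure and prove~\eqref{eq:Prediction};
Theorems~\ref{thm:Invariance} and~\ref{thm:Z} are the main results.
Correlation functions are computed in Section~\ref{sec:Correlations}.
In Section~\ref{sec:Toda} we identify the measure with a Toda bridge and find the minimum of the action.
The facts on total positivity and Whittaker functions that we quote are stated in the two appendices.
The final explicit formulas carry a bullet.

\section{Casimir operator and point symmetries}\label{sec:Casimir}

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak a\oplus\mathfrak n$ be a split real simple Lie algebra
of rank~$r$ with $m$ positive roots, so that $\dim\mathfrak g=r+2m$.
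Let $G$ be its connected adjoint group and let $N_-$, $A$, $N$ be the connected subgroups corresponding to the summands.
We fix a positive multiple $(\cdot,\cdot)$ of the Killing form; its scale plays the role of the coupling constant.
The form identifies $\mathfrak a^*$ with~$\mathfrak a$ and normalizes the Lebesgue measure on~$\mathfrak a$.
For ${\rm sl}(n,\mathbb R)$ we take the trace form.

The simple roots are $\alpha_1,\dots,\alpha_r$, the coroots are $\alpha^\vee=2\alpha/(\alpha,\alpha)$,
and $\rho$ and $\rho^\vee$ are the half-sums of positive roots and of positive coroots.
Choose Chevalley generators $e_i$, $f_i$ with $[e_i,f_i]=\alpha_i^\vee$ and set
\[
c_i=\tfrac12(\alpha_i,\alpha_i)=(e_i,f_i)^{-1},\qquad E=\sum_ic_ie_i.
\]
Let $\chi\colon N_-\to\mathbb R$ be the homomorphism with $\chi(\exp sf_i)=s$. Its differential is $(E,\cdot)$.
By $K$ we denote the maximal compact subgroup whose Lie algebra contains all $e_i-f_i$.

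Let $w_0$ be the longest element of the Weyl group~$\mathsf W$.
Put $h^*=-w_0h$ for $h\in\mathfrak a$ and $\alpha_{i^*}=\alpha_i^*$.
The product $w\in G$ of the elements $\exp(e_i)\exp(-f_i)\exp(e_i)$ along a reduced word for~$w_0$ satisfies
\[
\Ad(w)e_i=-f_{i^*},\qquad \Ad(w)f_i=-e_{i^*},\qquad w^2=1.
\]

The state space is $X=G/N_-$, with the base point~$o$. We use three coordinate systems,
\[
z=k\e^xo\ \text{ on }X,\qquad z=u\e^xo\ \text{ on }\Omega:=NAo,\qquad z=v\e^hwo\ \text{ on }w\Omega,
\]
where $k\in K$, $u\in N$, $v\in N_-$ and $x,h\in\mathfrak a$. The sets $g\Omega$, $g\in G$, are open, and we call them \emph{charts}.

A \emph{gauge} on an open set $D\subset X$ is a positive smooth function~$\Phi$ on the preimage of~$D$ in~$G$
such that $\Phi(gv)=\e^{\chi(v)}\Phi(g)$ for $v\in N_-$.
The ratio of two gauges is a function on an open subset of~$X$,
and $g\Phi:=\Phi(g^{-1}\,\cdot)$ is a gauge on~$gD$.
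The basic examples, on $X$ and on~$\Omega$, are
\[
\Phi_K(k\e^xv)=\e^{(\rho,x)+\chi(v)},\qquad \Phi_N(u\e^xv)=\e^{(\rho,x)+\chi(v)}.
\]
The Casimir element $C$ of the chosen form is a bi-invariant differential operator on~$G$. Hence
\[
\mathcal L^\Phi\phi:=\tfrac12\Phi^{-1}\big(C+|\rho|^2\big)(\Phi\phi)
\]
defines a differential operator on functions~$\phi$ on~$D$.
Below, elements of Lie algebras act as left-invariant vector fields on the respective groups.

\begin{theorem}\label{thm:Casimir}
In the above coordinates,
\begin{gather}
\mathcal L^{\Phi_N}=\tfrac12\Delta_x+\sum_ic_i\e^{(\alpha_i,x)}e_i,\label{eq:LN}\\
\mathcal L^{\Phi_K}=\tfrac12\Delta_x+\sum_ic_i\e^{(\alpha_i,x)}(e_i-f_i)+V(x),\qquad
V(x):=\sum_ic_i\e^{2(\alpha_i,x)}.\label{eq:LK}
\end{gather}
Each $g\in G$ pushes $\mathcal L^\Phi$ forward to $\mathcal L^{g\Phi}$.
Thus $\tilde t=t$, $\tilde z=gz$, $\tilde\phi=(g\Phi/\Phi)(gz)\,\phi$
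is a point symmetry of the equation $\phi_t=\mathcal L^\Phi\phi$ wherever it is defined.
\end{theorem}

\begin{proof}
Take an orthonormal basis $H_j$ of~$\mathfrak a$ and root vectors $E_\alpha\in\mathfrak n$, $F_\alpha\in\mathfrak n_-$ with $(E_\alpha,F_\alpha)=1$.
Then $C=\sum_jH_j^2-2\rho+2\sum_{\alpha>0}E_\alpha F_\alpha$.
The field $F_\alpha$ multiplies $\Phi\phi$ by the constant $(E,F_\alpha)$. Therefore,
\[
\tfrac12\big(C+|\rho|^2\big)(\Phi\phi)=\tfrac12\sum_j\big(H_j-(\rho,H_j)\big)^2(\Phi\phi)+E(\Phi\phi).
\]
In both gauges, the first sum gives $\frac12\Delta_x\phi$.
The relation $\Ad(\e^x)e_i=\e^{(\alpha_i,x)}e_i$ yields~\eqref{eq:LN}.
For~\eqref{eq:LK}, we write it as
$\Ad(\e^x)e_i=\e^{(\alpha_i,x)}(e_i-f_i)+\e^{2(\alpha_i,x)}\Ad(\e^x)f_i$ and use $f_i(\Phi\phi)=\Phi\phi$.
The last two claims hold since $C$ commutes with left translations.
\end{proof}

For ${\rm sl}(2,\mathbb R)$, the operator~\eqref{eq:LN} is $(\xi\p_\xi)^2+\xi\p_y$ with $\xi=\e^{(\alpha_1,x)}$.
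Multiplying $\phi$ by $\e^{-t/4}\xi^{1/2}$ and reversing the sign of~$y$,
we recover the equation~\eqref{eq:Fine} and its M\"obius symmetries from~\cite[Theorem~1]{KP}.

Every $\mathcal L^\Phi$ is conjugate to~\eqref{eq:LK} by a positive function.
It thus has the form $\mathcal A^\Phi+V^\Phi$, where $V^\Phi=\mathcal L^\Phi1$
and $\mathcal A^\Phi$ is $\frac12\sum_jH_j^2$ plus a smooth vector field.
Here the $H_j$ generate the right action of~$A$ on~$X$.
Consider the diffusion with generator~$\mathcal A^\Phi$ started at~$z$.
Restrict its law to the paths that stay in~$D$ during $[0,t]$ and weight it by $\exp\int_0^tV^\Phi(z_s)\,ds$.
We denote this $\sigma$-finite measure by~$Q_z^{\Phi,t}$.

\begin{lemma}\label{lem:Gauge}
We have $g_*Q_z^{\Phi,t}=Q_{gz}^{g\Phi,t}$ for $g\in G$.
If $\Phi'=\mu\Phi$ on the common domain of two gauges, then on the paths contained in this domain
\[
Q_z^{\Phi'\!,t}=\frac{\mu(z_t)}{\mu(z_0)}\,Q_z^{\Phi,t}.
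\]
\end{lemma}

\begin{proof}
The first claim follows from Theorem~\ref{thm:Casimir}.
Since $\mathcal L^{\Phi'}=\mu^{-1}\mathcal L^\Phi\mu$,
the change of gauge adds $\sum_j(H_j\ln\mu)H_j$ to the drift and $\mathcal A^\Phi\mu/\mu$ to the potential.
By It\^o's formula,
\[
\frac{\mu(z_s)}{\mu(z_0)}\exp\bigg(-\int_0^s\frac{\mathcal A^\Phi\mu}{\mu}(z_\tau)\,d\tau\bigg)
\]
is the Girsanov exponential for this change of drift.
It is bounded on $[0,t]$ until the exit from a relatively compact open subset of the common domain.
This proves the equality on the paths staying in such a subset. It remains to exhaust the domain.
\end{proof}

The measure $P^t:=Q_o^{\Phi_N,t}$ is a probability measure.
Under it, $x$ is a standard Brownian motion in~$\mathfrak a$, and $u$ is recovered from~$x$ by a linear ordinary differential equation.
We write $\mathbb E$ for the corresponding expectation.

\section{Convex paths}\label{sec:Convex}

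A continuous path $z_t=g_to$ is \emph{admissible} if its projection to $G/AN_-$ is of class~$C^1$
and its velocity at each time~$t$ is that of $\epsilon\mapsto g_t\exp(\epsilon E)AN_-$ at $\epsilon=0$.
This condition is $G$-invariant.
It does not depend on the lift~$g_t$ because $\Ad(N_-)E\subset E+\mathfrak a+\mathfrak n_-$.
In the three coordinate systems it reads
\begin{gather}\label{eq:Admissible}
\begin{split}
&k^{-1}\dot k=\sum_ic_i\e^{(\alpha_i,x)}(e_i-f_i),\\
&u^{-1}\dot u=\sum_ic_i\e^{(\alpha_i,x)}e_i,\qquad
v^{-1}\dot v=-\sum_ic_i\e^{-(\alpha_i,h)}f_i.
\end{split}
\end{gather}
By~\eqref{eq:LK} and Lemma~\ref{lem:Gauge}, all the measures $Q_z^{\Phi,t}$ are carried by admissible paths.

The set $\mathcal O=N_-AwN_-$ is a connected component of the big Bruhat cell.
For $g=v\e^hwv'\in\mathcal O$, we put
\[
h(g)=h,\qquad W(g)=\chi(v)+\chi(v').
\]
Points $z=go$ and $z'=g'o$ are \emph{opposite} if $g^{-1}g'\in\mathcal O$, and then $h(z,z'):=h(g^{-1}g')$.
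Since $(\e^hw)^{-1}=\e^{h^*}w$, this relation is symmetric and $h(z',z)=h(z,z')^*$.
Each opposite pair has a unique representation
\begin{gather}\label{eq:Pair}
(z,z')=(go,\,g\e^hwo),\qquad g\in G,\quad h\in\mathfrak a.
\end{gather}

\begin{definition}
An admissible path on an interval or on the circle $\mathbb R/\beta\mathbb Z$ is \emph{convex}
if its values at any two distinct times are opposite.
\end{definition}

The totally positive sets $N_{>0}$ and $N^-_{>0}$ used below are recalled in Appendix~\ref{sec:TP}.

\begin{lemma}\label{lem:Convex}
$(i)$ An admissible path contained in a chart is convex.

$(ii)$ An admissible path on $[0,t]$, or an admissible loop, is convex if $z_s$ is opposite to~$z_0$ for all times $s\ne0$.
In particular, a loop composed of two convex arcs is convex.

$(iii)$ A convex path from $o$ to $v\e^hwo$ lies in~$\Omega$ if and only if $v\in N^-_{>0}$.
\end{lemma}

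\begin{proof}
$(i)$ We may assume that the chart is~$\Omega$. Cut $[s,t]$ into $m$ subintervals.
By~\eqref{eq:Admissible}, the increment of~$u$ over each of them is a limit of products of elements $\exp(\epsilon e_i)$, $\epsilon>0$.
It therefore belongs to the closed monoid~$N_{\geqslant0}$.
Its image in $N/[N,N]\simeq\mathbb R^r$ has positive coordinates, so any word representing it contains all the letters.
The concatenation of $m$ such words contains a reduced word for~$w_0$ as a subword.
Hence $u_s^{-1}u_t\in N_{>0}$, and $AN_{>0}A\subset\mathcal O$ by~\eqref{eq:Lusztig}.

$(ii)$ Let $z_0=o$. The points opposite to~$o$ form the chart $w\Omega$, so $(i)$ applies to the rest of the path.

$(iii)$ Let the path be defined on $[0,t]$.
If it lies in~$\Omega$, then $u_t\in N_{>0}$ by the proof of~$(i)$, and $v\in N^-_{>0}$ by~\eqref{eq:Lusztig}.
Conversely, convexity gives $z_s=v_s\e^{h_s}wo$ for $s>0$.
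Reading the last equation in~\eqref{eq:Admissible} backward in time, we find $v_t^{-1}v_s\in N^-_{\geqslant0}$.
If $v_t\in N^-_{>0}$, then $v_s\in N^-_{>0}$, and $z_s\in\Omega$ by~\eqref{eq:Lusztig}.
\end{proof}

Take a smooth periodic lift~$g$ of a smooth admissible loop. Then $J:=g^{-1}\dot g\in E+\mathfrak a+\mathfrak n_-$.
Replacing $g$ by $gv$, where $v$ takes values in~$N_-$, gives
\begin{gather}\label{eq:LiftChange}
\tfrac12(J,J)\mapsto\tfrac12(J+\dot vv^{-1},J+\dot vv^{-1})=\tfrac12(J,J)+\frac d{dt}\chi(v).
\end{gather}
Hence the \emph{action}
\begin{gather}\label{eq:Action}
S[z]:=\frac12\int_0^\beta(J,J)\,dt=\int_0^\beta\Big(\tfrac12|\dot x|^2-V(x)\Big)dt
\end{gather}
is well defined and $G$-invariant. The second expression corresponds to the lift $g=k\e^x$.

\begin{remark}\label{rem:SLn}
Let $\mathfrak g={\rm sl}(n,\mathbb R)$, with $N$ upper triangular.
Given an operator~\eqref{eq:L}, choose a column~$y$ of its solutions such that $g=(y^{(n-1)},\dots,\dot y,y)$ has determinant one.
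This identifies the operators~\eqref{eq:L} having smooth coefficients and monodromy~$\pm1$ with the smooth admissible loops modulo~$G$.
Moreover, $\frac12(J,J)=-q_2$, so that the weight in~\eqref{eq:Formal} is~$\e^{-S}$.

The two notions of convexity agree.
If $L$ is convex, then no nonzero solution has $n$ zeros concentrated at $0$ and~$t$, where $0<t<\beta$.
Thus $g_0^{-1}g_t$ stays in the big Bruhat cell, and it lies in~$\mathcal O$ for small~$t$ by Lemma~\ref{lem:Convex}$(i)$.
Conversely, each closed proper arc of a convex loop lies in a chart by Lemma~\ref{lem:Convex}$(iii)$.
The lift $u\e^x$ has $J=E+\dot x$, so $L$ splits there into first-order factors, and Rolle's theorem bounds the number of zeros.
\end{remark}

\section{Lie reduction of path measures}\label{sec:Reduction}

We normalize the Haar measure $dv$ on~$N_-$ as in Appendix~\ref{sec:TP}.
The $G$-invariant measure $dz$ on~$X$ is normalized by $dz=\e^{2(\rho,h)}dv\,dh$ on~$w\Omega$,
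and the Haar measure on~$G$ by $dg=dz\,dv$.
In the coordinates~\eqref{eq:Pair}, we then have
\begin{gather}\label{eq:PairMeasure}
dz\,dz'=\e^{2(\rho,h)}dg\,dh.
\end{gather}
For $v\in N^-_{>0}$ and $h\in\mathfrak a$, the equality~\eqref{eq:Lusztig} gives unique
$u\in N$, $x\in\mathfrak a$ and $v'\in N_-$ with $v\e^hwv'=u\e^x$. The integral
\begin{gather}\label{eq:Psi}
\psi_\lambda(h)=\int_{N^-_{>0}}\e^{(\lambda,x)-\chi(v)-\chi(v')}\,\e^{(\rho,x+h)}\,dv,\qquad \lambda\in\mathfrak a_{\mathbb C},
\end{gather}
is the class-one Whittaker function, see Appendix~\ref{sec:Whittaker}.
Clearly, $|\psi_{\ii\lambda}|\leqslant\psi_0$ for $\lambda\in\mathfrak a$.

An \emph{observable} on $[0,t]$ is a nonnegative measurable $G$-invariant function~$F$ of convex paths on $[0,t]$ with $\mathbb EF<\infty$.

\begin{proposition}\label{pro:Reduction}
For each $t>0$, there is a measurable family of finite measures $R_h^t$, $h\in\mathfrak a$,
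on the convex paths from $o$ to $\e^hwo$ with the following properties.

$(i)$ For any gauge $\Phi$ on~$X$ and any $z\in X$, the restriction of $Q_z^{\Phi,t}$ to convex paths equals $\int B^t_{z,z'}\,dz'$.
Here $B^t_{z,z'}=0$ unless $z$ and $z'$ are opposite, and for the pair~\eqref{eq:Pair}
\begin{gather}\label{eq:Bridge}
B^t_{z,z'}=\frac{\Phi(g\e^hw)}{\Phi(g)}\,\e^{-(\rho,h)}\,g_*R^t_h.
\end{gather}

$(ii)$ For any observable $F$ on $[0,t]$, the function $\theta^F(h):=\int F\,dR_h^t$ satisfies
\begin{gather}\label{eq:Transform}
\int_{\mathfrak a}\theta^F(h)\psi_{\ii\lambda}(h)\,dh=\mathbb E\big[F\e^{\ii(\lambda,x_t)}\big]=:\Theta_F(\lambda),\qquad\lambda\in\mathfrak a.
\end{gather}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of convex paths from $o$ to $Awo$.
A convex path from $o$ to $v\e^hwo$ is uniquely written as $v\sigma$ with $\sigma\in\mathcal S$.
This identifies the convex paths issuing from~$o$ with $N_-\times\mathcal S$.
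On this set, consider the $\sigma$-finite measure
\begin{gather}\label{eq:Nu}
\nu^t=\e^{-(\rho,h)}\frac{\Phi(v)}{\Phi(v\e^hw)}\,Q_o^{\Phi,t}.
\end{gather}
Replacing $\Phi$ by $\mu\Phi$ multiplies the fraction by $\mu(z_0)/\mu(z_t)$.
By Lemma~\ref{lem:Gauge}, $\nu^t$ does not depend on the gauge.
By the same lemma, an element $v_0\in N_-$, which fixes~$o$, maps~\eqref{eq:Nu} to the same expression with the gauge $v_0\Phi$.
Thus $\nu^t$ is invariant under left translations of the factor~$N_-$.
The uniqueness of the Haar measure gives
\[
\nu^t=dv\otimes R^t
\]
for a $\sigma$-finite measure $R^t$ on~$\mathcal S$.

On the paths contained in~$\Omega$, we can evaluate~\eqref{eq:Nu} in the gauge~$\Phi_N$.
By Lemma~\ref{lem:Convex}, these paths form the set $N^-_{>0}\times\mathcal S$, which has full $P^t$-measure.
Since $\Phi_N(v)=\e^{\chi(v)}$ and $\Phi_N(v\e^hw)=\e^{(\rho,x)-\chi(v')}$, we obtain
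\begin{gather}\label{eq:Wiener}
P^t=\mathbf 1_{N^-_{>0}}(v)\,\e^{-\chi(v)-\chi(v')}\,\e^{(\rho,x+h)}\,dv\otimes R^t.
\end{gather}
Consequently, the law of~$h$ under~$P^t$ is $\psi_0$ times the $h$-marginal of~$R^t$.

The commutators of $\p_{x_j}$ with the drift in~\eqref{eq:LN} span the fields $\e^{(\alpha_i,x)}e_i$, and the $e_i$ generate~$\mathfrak n$.
By H\"ormander's theorem~\cite{Hormander}, $(u_t,x_t)$ has a density.
So does $h=h(u_t)+w_0x_t$.
Hence $R^t$ disintegrates as $\int R^t_h\,dh$ with finite measures~$R^t_h$,
and integrating~\eqref{eq:Wiener} with respect to~$v$ gives~$(ii)$.

Solving~\eqref{eq:Nu} for $Q_o^{\Phi,t}$ and using $dz'=\e^{2(\rho,h)}dv\,dh$, we get~$(i)$ for $z=o$.
The general case follows from the first claim of Lemma~\ref{lem:Gauge} and the invariance of~$dz'$.
\end{proof}

\begin{corollary}\label{cor:Theta}
The total mass $\theta_t(h)$ of~$R^t_h$ satisfies, for almost all~$h$,
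\begin{gather}\label{eq:Theta}
\theta_t(h)=\theta_t(h^*)=\int_{\mathfrak a}\e^{-t|\lambda|^2/2}\psi_{\ii\lambda}(h)\,\mathsf p(\lambda)\,d\lambda,
\end{gather}
where $\mathsf p$ is the Plancherel density~\eqref{eq:Plancherel}.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:Inversion} to~\eqref{eq:Transform} with $F=1$ and note that $\mathsf p$ is even.
The automorphism $e_i\mapsto e_{i^*}$, $f_i\mapsto f_{i^*}$ preserves $w$, $\chi$, $dv$ and~$N^-_{>0}$.
Therefore $\psi_{\ii\lambda^*}(h^*)=\psi_{\ii\lambda}(h)$, while $\mathsf p(\lambda^*)=\mathsf p(\lambda)$.
\end{proof}

\section{Schwarzian measure and partition function}\label{sec:Loops}

Under $Q_z^{\Phi_K,t}$, the coordinate $x$ is a Brownian motion weighted by $\exp\int V(x)\,ds$,
and $k$ is determined by~\eqref{eq:Admissible}.
In view of~\eqref{eq:Action}, this is the standard meaning of the expression $\e^{-S}\prod_sdx_s$ for open paths.
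We pass to loops by matching the endpoints of consecutive arcs.

\begin{definition}\label{def:Measure}
Choose times $t_1<\dots<t_l<t_{l+1}=t_1+\beta$ with $l\geqslant2$, and take the measures~\eqref{eq:Bridge} with $\Phi=\Phi_K$.
The \emph{unreduced Schwarzian measure} on the convex loops $\mathbb R/\beta\mathbb Z\to X$ is
\begin{gather}\label{eq:LoopMeasure}
\tilde{\mathcal M}_\beta=\mathbf 1_{\rm convex}\int_{X^l}
B^{t_2-t_1}_{z_1,z_2}\otimes B^{t_3-t_2}_{z_2,z_3}\otimes\dots\otimes B^{t_{l+1}-t_l}_{z_l,z_1}\,dz_1\cdots dz_l,
\end{gather}
where the $j$th factor describes the arc over $[t_j,t_{j+1}]$.
\end{definition}

The measures $B^t_{z,z'}$ are determined for almost all~$z'$ by~$Q_z^{\Phi_K,t}$.
Thus the definition involves only the weighted Wiener measure, and it contains no adjustable factor depending on~$\beta$.

\begin{theorem}\label{thm:Invariance}
The measure $\tilde{\mathcal M}_\beta$ does not depend on the chosen times, and $\Phi_K$ can be replaced by any gauge on~$X$.
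It is invariant under~$G$ and under rotations of the circle.
There is a unique measure $\mathcal M_\beta$ on the convex loops modulo~$G$ such that
\begin{gather}\label{eq:Quotient}
\int f\,d\tilde{\mathcal M}_\beta=\int\bigg(\int_Gf(gz)\,dg\bigg)d\mathcal M_\beta
\end{gather}
for all measurable $f\geqslant0$.
It is rotation invariant, and for any observable $F$ on $[0,t]$, $0<t<\beta$,
\begin{gather}\label{eq:TwoArcs}
\int F\,d\mathcal M_\beta=\int_{\mathfrak a}\theta^F(h)\,\theta_{\beta-t}(h)\,dh.
\end{gather}
\end{theorem}

\begin{proof}
Subarcs of a convex path are convex.
Hence the Markov property and the uniqueness of disintegration give, for every~$z$ and almost every~$z''$,
\[
B^{s+t}_{z,z''}=\mathbf 1_{\rm convex}\int_XB^s_{z,z'}\otimes B^t_{z',z''}\,dz'.
\]
After substitution into~\eqref{eq:LoopMeasure}, this indicator is absorbed by that of the loop.
Adding a time therefore does not change the measure.
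Any two sets of times have a common refinement, which proves the independence of the times and the rotation invariance.
A change of gauge multiplies the $j$th factor by $\mu(z_{j+1})/\mu(z_j)$, and the product of these ratios is one.

Now choose the two times $0$ and~$t$. The indicator is redundant by Lemma~\ref{lem:Convex}$(ii)$.
If the pair $(z,z')$ has the coordinates $(g,h)$, then $(z',z)$ has the coordinates $(g\e^hw,h^*)$, and $\e^hw\e^{h^*}w=1$.
The two fractions coming from~\eqref{eq:Bridge} thus cancel each other.
Since $(\rho,h^*)=(\rho,h)$, the two exponentials cancel the density in~\eqref{eq:PairMeasure}. As a result,
\[
\tilde{\mathcal M}_\beta=\int_Gg_*\mathcal M'\,dg,\qquad
\mathcal M'=\int_{\mathfrak a}R_h^t\otimes(\e^hw)_*R_{h^*}^{\beta-t}\,dh.
\]
This shows the $G$-invariance.
The measure $\mathcal M'$ lives on the slice $z_0=o$, $z_t\in Awo$.
By~\eqref{eq:Pair}, the space of convex loops is the direct product of~$G$ and this slice.
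Hence the image $\mathcal M_\beta$ of~$\mathcal M'$ in the orbit space satisfies~\eqref{eq:Quotient}.
By the same product structure, every nonnegative measurable invariant function occurs as the inner integral in~\eqref{eq:Quotient}.
So $\mathcal M_\beta$ is unique and, in particular, independent of~$t$ and rotation invariant.
Formula~\eqref{eq:TwoArcs} follows from the expression for~$\mathcal M'$ and Corollary~\ref{cor:Theta}.
\end{proof}

We call $\mathcal M_\beta$ the \emph{Schwarzian measure} of~$G$.

\begin{remark}
For ${\rm sl}(2,\mathbb R)$, the curve $k$ is a diffeomorphism of the circle, and $(\alpha_1,x)$ is the logarithm of its derivative.
Integrating out the constant mode of~$x$ turns Definition~\ref{def:Measure} into the definition used in~\cite{BLW}, with $\sigma^2=2\beta$ in the notation there.
In general, each proper arc lies in a chart, where the weight disappears and $\dot x$ is the Miura field.
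The Gelfand--Dickey bracket has constant coefficients in terms of this field~\cite{DS}.
This is the formal reason to read $\mathcal DL$ as $\prod_tdx_t$. It motivates the definition and is not used in the proofs.
\end{remark}

For $\tau>0$ and $\zeta\in\mathfrak a_{\mathbb C}$, with the form extended bilinearly, put
\[
\Pi(\zeta)=\prod_{\alpha>0}(\zeta,\alpha^\vee),\qquad
\mathcal Z_\tau(\zeta)=\frac{\Pi(\zeta)}{(2\pi)^{r/2}\,\tau^{\dim G/2}}\exp\frac{2\pi^2(\zeta,\zeta)}{\tau}.
\]

\begin{theorem}\label{thm:Z}
The Schwarzian measure is finite, and its total mass is
\begin{gather}\label{eq:Z}
\result Z(\beta)=(2\pi)^{-r/2}\,\Pi(\rho^\vee)\,\beta^{-\dim G/2}\exp\frac{2\pi^2|\rho^\vee|^2}{\beta}.
\end{gather}
More generally, for any observable $F$ on $[0,t]$ with $0<t<\beta$,
\begin{gather}\label{eq:FreeField}
\result\int F\,d\mathcal M_\beta=\mathbb E\Big[F\,\mathcal Z_{\beta-t}\Big(\rho^\vee+\frac{\ii x_t}{2\pi}\Big)\Big].
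\end{gather}
\end{theorem}

\begin{proof}
Substitute~\eqref{eq:Theta} into~\eqref{eq:TwoArcs}.
Fubini's theorem applies since $\int\theta^F\psi_0\,dh=\mathbb EF<\infty$ and $\mathsf p$ grows at most exponentially.
By~\eqref{eq:Transform},
\begin{gather}\label{eq:Spectral}
\int F\,d\mathcal M_\beta=\int_{\mathfrak a}\e^{-(\beta-t)|\lambda|^2/2}\,\Theta_F(\lambda)\,\mathsf p(\lambda)\,d\lambda.
\end{gather}
The identity $|\Gamma(\ii s)|^{-2}=\pi^{-1}s\sinh\pi s$ and the Weyl denominator formula for coroots give
\[
\mathsf p(\lambda)=\frac{\Pi(\lambda)}{(2\pi)^{r+m}|\mathsf W|}\sum_{\sigma\in\mathsf W}(\det\sigma)\,\e^{2\pi(\sigma\rho^\vee,\lambda)}.
\]
The polynomial $\Pi$ is $\mathsf W$-alternating,
and the bounded function $\Theta_F$ is $\mathsf W$-invariant by~\eqref{eq:Transform} and~(W1).
All the summands thus contribute equally to~\eqref{eq:Spectral},
and we can replace $\mathsf p(\lambda)$ there by $(2\pi)^{-r-m}\Pi(\lambda)\e^{2\pi(\rho^\vee,\lambda)}$.

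As an alternating polynomial of the least degree, $\Pi$ is harmonic.
Its mean with respect to an isotropic Gaussian measure is therefore its value at the center. This gives
\[
(2\pi)^{-r-m}\int_{\mathfrak a}\Pi(\lambda)\,\e^{2\pi(\zeta,\lambda)-\tau|\lambda|^2/2}\,d\lambda=\mathcal Z_\tau(\zeta)
\]
for real~$\zeta$ and, by analyticity, for complex~$\zeta$.
Inserting $\Theta_F(\lambda)=\mathbb E[F\e^{\ii(\lambda,x_t)}]$ and interchanging the integrals, we obtain~\eqref{eq:FreeField}.
For $F=1$ we have $\Theta_F(\lambda)=\e^{-t|\lambda|^2/2}$, and \eqref{eq:Spectral} equals $\mathcal Z_\beta(\rho^\vee)$.
\end{proof}

For ${\rm sl}(n,\mathbb R)$, we have $\dim G=n^2-1$ and $|\rho^\vee|^2=n(n^2-1)/12$.

\begin{corollary}
The prediction~\eqref{eq:Prediction} holds for every $n\geqslant2$,
with the constant $(2\pi)^{-(n-1)/2}\prod_{j=1}^{n-1}j!$ for the above Haar measure.
\end{corollary}

\section{Generating correlation functions}\label{sec:Correlations}

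The basic invariants of a convex loop are the \emph{bilocal fields} $h(z_s,z_t)\in\mathfrak a$.
Their joint law at arbitrary times is determined by~\eqref{eq:FreeField}.
When the chords $(s,t)$ do not cross, the Wiener integral can be evaluated recursively.

Let $\mathcal I$ be a finite family of intervals $I=[s_I,t_I]\subset(0,\beta)$ with distinct endpoints,
any two of which are disjoint or nested.
Set $\bar{\mathcal I}=\mathcal I\cup\{[0,\beta]\}$.
For $I\in\mathcal I$, let $I^+$ be the smallest member of~$\bar{\mathcal I}$ that strictly contains~$I$.
For $I\in\bar{\mathcal I}$, let $\tau_I>0$ be the length of the part of~$I$ not covered by smaller members.
Given a measurable function $f\geqslant0$ with $\int f\psi_0^2\,dh<\infty$, we define the bounded kernel
\[
T_f(\lambda,\lambda')=\int_{\mathfrak a}f(h)\,\psi_{\ii\lambda}(h)\,\psi_{-\ii\lambda'}(h)\,dh.
\]

\begin{theorem}\label{thm:Correlations}
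For any such functions $f_I$, $I\in\mathcal I$,
\[
\result\int\prod_{I\in\mathcal I}f_I\big(h(z_{s_I},z_{t_I})\big)\,d\mathcal M_\beta
=\int\prod_{I\in\mathcal I}T_{f_I}(\lambda_{I^+},\lambda_I)
\prod_{I\in\bar{\mathcal I}}\e^{-\tau_I|\lambda_I|^2/2}\,\mathsf p(\lambda_I)\,d\lambda_I,
\]
where each $\lambda_I$ runs through~$\mathfrak a$. Both integrals converge absolutely.
\end{theorem}

\begin{proof}
Let $F_I$ be the product of the factors on the left that correspond to intervals strictly inside~$I$,
and let $F_I'=F_I\,f_I(h(z_{s_I},z_{t_I}))$.
We view both as functions of the path over~$I$, with the time origin shifted to~$s_I$.
We show by induction, starting from minimal intervals, that they are observables, and we compute their transforms~$\Theta$.

Under the Wiener measure, the part of the path after time~$s$, translated by $(u_s\e^{x_s})^{-1}$,
is the path from~$o$ driven by $x_{s+\cdot}-x_s$.
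An invariant function of the path over~$I$ thus depends only on the increments of~$x$ within~$I$.
By their independence,
\begin{gather}\label{eq:Rule1}
\Theta_{F_I}(\lambda)=\e^{-\tau_I|\lambda|^2/2}\prod_{\tilde I\colon\tilde I^+=I}\Theta_{F'_{\tilde I}}(\lambda).
\end{gather}
The factors in the product are bounded by the induction hypothesis.
Lemma~\ref{lem:Inversion} and~\eqref{eq:Transform} give
$\theta^{F_I}=\int\Theta_{F_I}(\lambda')\psi_{-\ii\lambda'}\,\mathsf p(\lambda')\,d\lambda'\leqslant{\rm const}\cdot\psi_0$.
Since $\theta^{F_I'}=f_I\theta^{F_I}$, formula~\eqref{eq:Wiener} shows that
$\mathbb EF'_I\leqslant{\rm const}\int f_I\psi_0^2\,dh<\infty$, and then
\begin{gather}\label{eq:Rule2}
\Theta_{F'_I}(\lambda)=\int_{\mathfrak a}T_{f_I}(\lambda,\lambda')\,\Theta_{F_I}(\lambda')\,\mathsf p(\lambda')\,d\lambda'.
\end{gather}
This completes the induction.
Finally, choose $t<\beta$ larger than all~$t_I$ and apply~\eqref{eq:Spectral} to the entire product.
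Its transform is expanded by the rule~\eqref{eq:Rule1} for $[0,t]$ and then by alternating~\eqref{eq:Rule2} and~\eqref{eq:Rule1}.
\end{proof}

For ${\rm sl}(n,\mathbb R)$, write $h={\rm diag}(h_1,\dots,h_n)$.
Then $\exp h_1(z_s,z_t)=|(g_s^{-1}g_t)_{1n}|$.
In the setting of Remark~\ref{rem:SLn}, this is the modulus of the Cauchy function of~$L$,
that is, of the value at~$t$ of the solution with initial data $(0,\dots,0,1)$ at~$s$.

\begin{corollary}
For ${\rm sl}(n,\mathbb R)$ and $a>0$, Theorem~\ref{thm:Correlations} applies to $f(h)=\e^{-nah_1}$, and
\[
\result T_f(\lambda,\lambda')=\frac1{\sqrt n\,\Gamma(na)}\prod_{j,k=1}^n\Gamma(a+\ii\lambda_j-\ii\lambda'_k).
\]
\end{corollary}

\begin{proof}
In~(W3), take $\kappa_j=a+\ii\lambda_j$ and $\kappa'_k=-\ii\lambda'_k$, and put $\xi=h+b(1,\dots,1)$, so that $d\xi=\sqrt n\,db\,dh$.
The integral with respect to~$b$ equals $\Gamma(na)\e^{-nah_1}$.
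The case $\lambda=\lambda'=0$ gives $\int f\psi_0^2\,dh<\infty$.
\end{proof}

For $n=2$, these are the rules found in~\cite{MTV} and proved in~\cite{Losev}.

\section{Toda reduction and minimal action}\label{sec:Toda}

Given a convex loop, put $h_t=h(z_0,z_t)$ for $0<t<\beta$.
If $z_0=o$, then $z_t=v_t\e^{h_t}wo$, and \eqref{eq:Admissible} determines $v$ from~$h$ up to a constant left factor.
Thus the function~$h$ determines the loop modulo~$G$. The same equation gives
\begin{gather}\label{eq:U}
\frac d{dt}\chi(v_t)=-U(h_t),\qquad U(h):=\sum_ic_i\e^{-(\alpha_i,h)}.
\end{gather}
The next statement extends the reduction of~\eqref{eq:Fine} to the heat equation with an exponential potential~\cite[Section~5]{KP}.
It is the counterpart for loops of the Pitman-type theorems of~\cite{Chhaibi,MY,OC}.

\begin{proposition}
For $0<s<t<\beta$, the image of $\mathcal M_\beta$ under the map $z\mapsto h|_{[s,t]}$ has the density
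\[
\theta_s(h_s)\exp\bigg(-\int_s^tU(h_\tau)\,d\tau\bigg)\theta_{\beta-t}(h_t)
\]
with respect to Brownian motion in~$\mathfrak a$ with Lebesgue initial distribution.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Convex}$(ii)$, a path from~$o$ is convex on $[0,t]$
exactly when it is convex on $[0,s]$ and stays in~$w\Omega$ afterward.
On this chart we use the gauge $w\Phi_N$, whose value at $v\e^hw$ is $\e^{-(\rho,h)}$.
The Markov property, \eqref{eq:Nu} and Lemma~\ref{lem:Gauge} give
\[
\nu^t=\nu^s\otimes\e^{\chi(v_t)-\chi(v_s)}\,Q_{z_s}^{w\Phi_N,t-s}.
\]
Under $Q^{w\Phi_N}$, the coordinate $h=w_0x$ is a Brownian motion, and the weight is computed from~\eqref{eq:U}.
Since $v_s^{-1}v_t$ depends only on $h|_{[s,t]}$, we can replace $dv_s$ by $dv_t$ in $\nu^s=dv_s\otimes R^s$.
Hence $R^t$ is obtained from~$R^s$ by continuing~$h$ as a Brownian motion with the weight $\exp(-\int_s^tU\,d\tau)$.
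It remains to apply~\eqref{eq:TwoArcs}.
\end{proof}

In contrast to~\eqref{eq:Action}, the Toda Lagrangian $\frac12|\dot h|^2+U(h)$ is convex.
We use this to show that the exponent in~\eqref{eq:Z} is minus the global minimum of the action.

Write $2\rho^\vee=\sum_id_i\alpha_i^\vee$, where $d_i>0$, and set $E_-=\sum_i(d_i/c_i)f_i$ and $\omega=\pi/\beta$.
The triple $(E,2\rho^\vee,E_-)$ defines the principal homomorphism $\iota\colon{\rm SL}(2,\mathbb R)\to G$, which is trivial on~$-1$.
The \emph{principal loop} is $z^0_t=g^0_to$ with $g_t^0=\exp t(E-\omega^2E_-)$.

\begin{theorem}\label{thm:Energy}
The principal loop is convex. If $h^0$ is its function~$h$, then every smooth convex loop satisfies
\[
\result S[z]\geqslant-\frac{2\pi^2|\rho^\vee|^2}{\beta}+\frac12\int_0^\beta|\dot h-\dot h^0|^2\,dt.
\]
The value $-2\pi^2|\rho^\vee|^2/\beta$ is attained exactly on the $G$-orbit of~$z^0$.
\end{theorem}

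\begin{proof}
The element $\iota\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ sends $\rho^\vee$ to $-\rho^\vee$ and $E$ to~$-E_-$.
It therefore equals $\e^bw$, where $b\in\mathfrak a$ is given by $c_i\e^{-(\alpha_i,b)}=d_i/c_i$.
The Bruhat decomposition in ${\rm SL}(2,\mathbb R)$ shows that $g^0_t\in\mathcal O$ for $0<t<\beta$, with
\[
h^0_t=b+2\rho^\vee\ln\ell(t),\qquad\ell(t)=\omega^{-1}\sin\omega t.
\]
Thus $z^0$ is convex, and $\ddot h^0=-2\rho^\vee\ell^{-2}=\nabla U(h^0)$.
Since $(E,E_-)=2|\rho^\vee|^2$, we have $S[z^0]=-\beta\omega^2(E,E_-)=-2\pi^2|\rho^\vee|^2/\beta$.

For a general loop, take the lift $g=k\e^x\exp\sum_ib_if_i$, where $\sum_ib_i\alpha_i=-\dot x$.
It is smooth and periodic, and $J\in E+\mathfrak n_-$.
After a left translation, $g_0=1$.
For $0<t<\beta$, write $g=v\e^hwv'$.
By~\eqref{eq:Admissible}, the logarithmic derivative of the lift $v\e^hw$ is $E+w_0\dot h$.
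Hence \eqref{eq:LiftChange} and~\eqref{eq:U} give
\begin{gather}\label{eq:Lagrangians}
\tfrac12(J,J)=\tfrac12|\dot h|^2+U(h)+\frac d{dt}W(g).
\end{gather}
The same identity holds for~$g^0$.

We next compare the two loops near $t=0$. Put $a=\exp(\rho^\vee\ln\epsilon)$ with small $\epsilon>0$.
The curve $s\mapsto a^{-1}g_{\epsilon s}a$, $|s|\leqslant1$, has the logarithmic derivative $\epsilon\Ad(a^{-1})J=E+O(\epsilon^2)$.
So $a^{-1}g_{\pm\epsilon}a$ is $O(\epsilon^2)$-close to $\exp(\pm E)$, which belongs to the open set~$\mathcal O$ by Lemma~\ref{lem:Convex}$(i)$.
For $g'\in\mathcal O$, we have
\[
h(ag'a^{-1})=h(g')+2\rho^\vee\ln\epsilon,\qquad W(ag'a^{-1})=\epsilon^{-1}W(g').
\]
Consequently, at $t=\epsilon$ and at $t=\beta-\epsilon$,
\[
\eta:=h-h^0=O(\epsilon^2),\qquad W(g)-W(g^0)=O(\epsilon),\qquad\dot h^0=O(\epsilon^{-1}).
\]

Subtract the two identities~\eqref{eq:Lagrangians} and integrate over $[\epsilon,\beta-\epsilon]$.
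Integrate the term $(\dot h^0,\dot\eta)$ by parts, using $\ddot h^0=\nabla U(h^0)$.
All the boundary terms are $O(\epsilon)$, and in the limit
\[
S[z]-S[z^0]=\int_0^\beta\Big(\tfrac12|\dot\eta|^2+U(h^0+\eta)-U(h^0)-(\nabla U(h^0),\eta)\Big)dt.
\]
The inequality follows from the convexity of~$U$.
If $S[z]=S[z^0]$, then $\eta$ is constant and tends to zero at the endpoints.
Thus $h=h^0$, and the loops are $G$-equivalent.
\end{proof}

Remark~\ref{rem:SLn} translates this into a statement on differential operators.

\begin{corollary}
Every convex operator~\eqref{eq:L} with smooth coefficients satisfies
\[
\result\int_0^\beta q_2\,dt\leqslant\frac{\pi^2n(n^2-1)}{6\beta},
\]
with equality only for $L=\prod_{j=1}^n\big(\p_t-\ii\pi(n+1-2j)/\beta\big)$.
\end{corollary}

For $n=2$, this is the classical bound for the mean of a Schwarzian derivative, see~\cite{BFP}.
Related results on plane convex curves are due to Hildebrand~\cite{Hildebrand},
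and the energy on symplectic leaves of $W$-algebras was examined in~\cite{BN}.

\section{Conclusion}

The operator of the equation~\eqref{eq:Fine} is a Casimir operator,
and this property singles out a Kolmogorov equation for every split real simple group~$G$.
Its point symmetries change the path measure only by factors at the endpoints, which cancel on loops.
This gave the $G$-invariant measure of Theorem~\ref{thm:Invariance}.
The reduction by the stabilizer of a point, together with total positivity, turned integrals over loops into ordinary Wiener integrals.
From this we derived the partition function~\eqref{eq:Z}, and thus the prediction~\eqref{eq:Prediction},
as well as the noncrossing correlation functions.
By Theorem~\ref{thm:Energy}, the partition function is exactly a constant times $\beta^{-\dim G/2}\e^{-\min S}$.

Some questions are not treated here.
For crossing chords, we have the representation~\eqref{eq:FreeField} but no evaluation in terms of special functions;
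the rank-one results of~\cite{MTV} suggest $6j$-symbols.
We have not considered curves with nontrivial monodromy.
Chemical potentials for the higher-spin charges should correspond to Casimir operators of higher order,
which do not generate diffusions and require other methods.

\appendix

\section{Total positivity}\label{sec:TP}

The following facts are taken from~\cite{BZ,Lusztig}.
The monoid $N_{\geqslant0}$ generated by the elements $\exp(se_i)$, $s\geqslant0$, is closed in~$N$.
For a reduced word $(i_1,\dots,i_m)$ of~$w_0$, the products
$\exp(s_1e_{i_1})\cdots\exp(s_me_{i_m})$ with all $s_j>0$ bijectively parameterize an open set $N_{>0}\subset N$, which does not depend on the word.
A longer product with positive parameters belongs to~$N_{>0}$
if its word contains a reduced word of~$w_0$ as a (not necessarily consecutive) subword.
In particular, $N_{>0}N_{\geqslant0}=N_{>0}$.
The sets $N^-_{\geqslant0}$ and $N^-_{>0}$ are defined in the same way with $f_i$ in place of~$e_i$.
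The two descriptions of the positive part of the flag manifold agree~\cite[Theorem~8.7]{Lusztig}.
With the positivity of generalized minors on~$N_{>0}$, this gives
\begin{gather}\label{eq:Lusztig}
N_{>0}AN_-=N^-_{>0}AwN_-.
\end{gather}

Let $\gamma_j$ be the image of $\alpha_{i_j}$ under the product of the simple reflections with indices $i_1,\dots,i_{j-1}$.
In the coordinates $v=\exp(s_1f_{i_1})\cdots\exp(s_mf_{i_m})$, we normalize the Haar measure of~$N_-$ as
\[
dv=\prod_{j=1}^ms_j^{(\rho,\gamma_j^\vee)-1}ds_j.
\]
The element $x$ in~\eqref{eq:Psi} is $w_0h-\sum_j\gamma_j^\vee\ln s_j$.
Thus $\e^{(\rho,x+h)}dv=\prod_jds_j/s_j$ is the toric measure used in~\cite{Chhaibi,Rietsch}.

\section{Whittaker functions}\label{sec:Whittaker}

Let $\mathcal H=-\frac12\Delta+U$ be the quantum Toda Hamiltonian on~$\mathfrak a$, with $U$ as in~\eqref{eq:U}.
We use three known results.

\medskip\noindent
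(W1) \emph{Integral representation} \cite{Chhaibi,Givental,Rietsch}.
The integral~\eqref{eq:Psi} converges absolutely for all $\lambda\in\mathfrak a_{\mathbb C}$ and is $\mathsf W$-invariant in~$\lambda$.
It is a smooth solution of $\mathcal H\psi_\lambda=-\frac12(\lambda,\lambda)\psi_\lambda$.
It is the class-one Whittaker function normalized so that, for real strictly dominant~$\lambda$,
$\e^{-(\lambda,h)}\psi_\lambda(h)\to\prod_{\alpha>0}\Gamma\big((\lambda,\alpha^\vee)\big)$ as all $(\alpha_i,h)\to+\infty$.

\medskip\noindent
(W2) \emph{Plancherel theorem} \cite{STS,Wallach}.
The transform $\hat\phi(\lambda)=\int\phi\,\psi_{\ii\lambda}\,dh$ extends from $C_c^\infty(\mathfrak a)$
to an isometry of $L^2(\mathfrak a,dh)$ onto the $\mathsf W$-invariant part of $L^2(\mathfrak a,\mathsf p\,d\lambda)$, where
\begin{gather}\label{eq:Plancherel}
\mathsf p(\lambda)=\frac1{(2\pi)^r|\mathsf W|}\prod_{\alpha>0}\big|\Gamma\big(\ii(\lambda,\alpha^\vee)\big)\big|^{-2}.
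\end{gather}
It takes $\mathcal H$ to the multiplication by $|\lambda|^2/2$.

\medskip\noindent
(W3) \emph{Bump--Stade identity} \cite{OSZ,Stade}.
For ${\rm sl}(n,\mathbb R)$ and $\kappa\in\mathbb C^n$, extend the Whittaker function to~$\mathbb R^n$ by
$\Psi_\kappa\big(h+b(1,\dots,1)\big)=\e^{b\sum_j\kappa_j}\psi_{\kappa^0}(h)$, where $\kappa^0$ is the traceless part of~$\kappa$.
If ${\rm Re}(\kappa_j+\kappa'_k)>0$ for all $j$ and~$k$, then
\[
\int_{\mathbb R^n}\exp(-\e^{\xi_1})\,\Psi_\kappa(\xi)\,\Psi_{\kappa'}(\xi)\,d\xi=\prod_{j,k=1}^n\Gamma(\kappa_j+\kappa'_k).
\]

We also need an inversion formula for functions that are not known in advance to be square integrable.

\begin{lemma}\label{lem:Inversion}
Let $\int|\vartheta|\psi_0\,dh<\infty$, and let $\hat\vartheta(\lambda)=\int\vartheta\,\psi_{\ii\lambda}\,dh$ be $O(\e^{-\delta|\lambda|^2})$ on~$\mathfrak a$ for some $\delta>0$.
Then $\vartheta=\int\hat\vartheta(\lambda)\,\psi_{-\ii\lambda}\,\mathsf p(\lambda)\,d\lambda$ almost everywhere.
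\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(\mathfrak a)$ and put $\phi_\epsilon=\e^{-\epsilon\mathcal H}\phi$.
By~(W2), $\phi_\epsilon=\int\e^{-\epsilon|\lambda|^2/2}\hat\phi(-\lambda)\,\psi_{\ii\lambda}\,\mathsf p\,d\lambda$.
Since $\hat\phi$ is bounded and $|\psi_{\ii\lambda}|\leqslant\psi_0$, Fubini's theorem gives
\[
\int\vartheta\,\phi_\epsilon\,dh=\int\e^{-\epsilon|\lambda|^2/2}\,\hat\phi(-\lambda)\,\hat\vartheta(\lambda)\,\mathsf p(\lambda)\,d\lambda.
\]
The function $\psi_0$ is positive and $\mathcal H\psi_0=0$.
Hence, along a Brownian motion~$h$, the process $\psi_0(h_s)\exp(-\int_0^sU\,d\tau)$ is a positive local martingale and thus a supermartingale.
Choose $M$ with $|\phi|\leqslant M\psi_0$.
The Feynman--Kac formula shows that $|\phi_\epsilon|\leqslant M\psi_0$ and that $\phi_\epsilon\to\phi$ pointwise as $\epsilon\to0$.
Dominated convergence on both sides yields the claimed equality tested against~$\phi$.
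\end{proof}

\end{document}
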